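# Disjoint minimal hypersurfaces in a half-space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a hyperplane cuts a properly immersed minimal hypersurface in $\mathbb R^{n+1}$ with density $\theta$ at infinity into at most $2\theta$ pieces. This is sharp in every dimension. We also show that the supports of two disjoint minimal graphs asymptotically fill the two sides of an area-minimizing boundary, which is a hyperplane when $n\le 7$.

## 1. Introduction

Suppose that $w>0$ solves
$$\operatorname{div}\frac{\nabla w}{\sqrt{1+|\nabla w|^2}}=0$$
in a nonempty open set $G\subset\mathbb R^n$, $n\ge2$, and tends to zero at every point of $\partial G$. Its graph is a *minimal graph supported on* $G$. We extend $w$ by zero.

Meeks asked for the largest number $s(n)$ of such graphs with disjoint supports; see [9]. Li and Wang [7] proved $s(n)\le 2^{n+1}(n+1)$. Tkachev [16] improved this to $e(n+1)^2$ and showed $s(2)\le3$. Further partial results are in [15, 1, 17]. The value $s(n)=2$ was found recently, for $n=2$ in [18] and for all $n$ by Qiu and Yin [12].

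Two questions remain. The first concerns the counting principle behind the problem. The general bounds in [7, 16] use the graph property only to control area. Their proofs show that a hyperplane cuts a minimal hypersurface of density $\theta$ at infinity into at most $2^{n+1}\theta$, respectively $e(n+1)\theta$, pieces. For surfaces, the method of Ahlfors gives the sharp constant (see [10, 16]). To our knowledge, the sharp constant was unknown for $n\ge3$.

**Theorem 1.1.** *Let $\Sigma$ be a properly immersed minimal hypersurface without boundary in $\mathbb R^{n+1}$, with finite density at infinity*
$$\theta=\lim_{R\to\infty}\frac{|\Sigma\cap B_R|}{(\omega_{n-1}/n)R^n}.$$
*Then, for every hyperplane $H$, the manifold $\Sigma\setminus H$ has at most $2\theta$ components.*

Here $\omega_{n-1}$ is the area of $S^{n-1}$. Areas and components are taken in the parameter manifold. Equality holds for a union of hyperplanes transverse to $H$. It also holds for Enneper's surface times $\mathbb R^{n-2}$: its density is $3$, and the coordinate function $\operatorname{Im}(\zeta-\zeta^3/3)$ has six nodal domains.

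The second question is what two disjoint graphs can look like. Write $X=(x,y)\in\mathbb R^n\times\mathbb R$, and equip $\mathbb H=\{y>0\}$ with the hyperbolic metric $y^{-2}|dX|^2$.

**Theorem 1.2.** *Let $w_1,w_2$ define minimal graphs with disjoint supports $G_1,G_2\subset\mathbb R^n$, and let $D\ge0$ be the hyperbolic distance between the graphs. Every sequence $\rho_k\to\infty$ has a subsequence with the following properties. There are an open, locally perimeter-minimizing set $\Omega_1\subset\mathbb R^n$ with $0\in\partial\Omega_1$, and angles $\alpha_1,\alpha_2\in(0,\pi/2]$ with*
$$\tan\frac{\alpha_1}2\,\tan\frac{\alpha_2}2=e^{-D},\tag{1.1}$$
*such that, for $\Omega_2=\mathbb R^n\setminus\overline{\Omega_1}$ and $j=1,2$:*

(i) *$G_j/\rho_k\to\Omega_j$ in $L^1_{\rm loc}$;*

(ii) *$w_j(\rho_kx)/\rho_k\to\tan\alpha_j\cdot\operatorname{dist}(x,\partial\Omega_j)$ locally in measure on $\Omega_j$, where $\tan(\pi/2)=\infty$;*

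(iii) *if $D>0$ or $n\le7$, then $\Omega_1$ is a half-space.*

Thus $\mathbb R^n\setminus(G_1\cup G_2)$ always has density zero at infinity, and
$$\liminf_{\rho\to\infty}\ \rho^{-1}\max_{|x|\le\rho}w_j\ \ge\ \frac1{\sinh D}.$$
For $n\le7$, each support has density exactly $1/2$. The dimension in (iii) is optimal, because the nodal domains of the Bombieri–De Giorgi–Giusti solution [2] on $\mathbb R^8$ are the two sides of the Simons cone. The argument of [12] finds partial structure along one selected sequence of scales. Theorem 1.2 identifies the whole limit along every sequence. We do not prove that the limit is unique, or that $\Omega_1$ must be a cone when $n\ge8$.

Theorem 1.2 is proved in Section 4. Theorem 1.1 follows from an estimate for the *angular density* used in [16],
$$\Theta(\Sigma)=\liminf_{R\to\infty}\frac1{\ln R}\int_{\Sigma\cap\{1<|X|<R\}}\frac1{|X|^n}.$$
For $\Sigma\subset\mathbb H$, define its *order* $\mu\in[0,1]$ as the infimum of those $p\ge0$ for which $y/(1+|X|)^p$ is bounded on $\Sigma$.

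**Theorem 1.3.** *Let $\Sigma$ be a nonempty minimal hypersurface, properly immersed in the open half-space $\mathbb H$, of order $\mu$. Then*
$$\Theta(\Sigma)\ge\Big(1-\frac\mu2\Big)\omega_{n-1}\ge\frac{\omega_{n-1}}2 .$$

Nothing is assumed about the behaviour of $\Sigma$ near $\partial\mathbb H$. Non-horizontal half-hyperplanes give equality in both inequalities, and horizontal hyperplanes give equality in the first. The bound $\Theta\ge\pi$ for two-dimensional graphs is [16, Theorem 1.4]. The first inequality is the counterpart for minimal hypersurfaces of the Friedland–Hayman bound [4] on the order of a subharmonic function.

**Corollary 1.4.** *Let $M$ be a nonempty compact immersed minimal hypersurface of $S^n$, with interior in an open hemisphere and boundary in its equator. Then $|M|\ge\omega_{n-1}/2$. Equality holds only for half of a great sphere.*

The main point is that the hyperbolic distance to $\Sigma$ becomes superharmonic off $\Sigma$ when $\mathbb H$ is rotated about its boundary to fill $\mathbb R^{n+2}$. Jensen's formula in $\mathbb R^{n+2}$ then produces exactly the angular density. This argument requires codimension one.

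The hyperbolic metric was applied to intersection properties of minimal hypersurfaces by Naff and Zhu [11], and to Meeks' problem in [12]. Our curvature comparison is of Heintze–Karcher type [5]. Lemma 2.1(b) is the inequality behind [12, Lemma 3.1]. Inward minimizing subgraphs, separating minimizers and the equality case of the distance comparison are also used in [12]. The new steps are Lemmas 3.1, 4.1 and 4.2.

We use the following notation:

- $\Pi=\partial\mathbb H$, identified with $\mathbb R^n$;
- $\mathbf e$ is the upward unit vector;
- $B_R$ is the Euclidean ball of radius $R$ about the origin of $\mathbb R^{n+1}$;
- $d$ is the hyperbolic distance.

Gradients, curvatures and measures are Euclidean.

## 2. The hyperbolic distance estimates

### 2.1. The main inequality

Parametrize a hyperbolic geodesic by hyperbolic arclength $t$. Let $N$ be its Euclidean unit tangent, and put $a=\langle N,\mathbf e\rangle=\cos\gamma$. Then $y'=ay$ and $a'=a^2-1$, so $(1/y)''=1/y$. Hence
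$$\frac{y(t)}{y(0)}=\cosh t+a(t)\sinh t,\qquad \tan\frac{\gamma(t)}2=e^t\tan\frac{\gamma(0)}2.\tag{2.1}$$

The hyperbolic parallels of a smooth hypersurface move with Euclidean normal speed $y$. Let $A=\nabla N$ be their shape operator. The Hessian of $y$ on a parallel is $-aA$, so the principal curvatures satisfy
$$\kappa_i'=a\kappa_i-y\kappa_i^2.\tag{2.2}$$
Put $\sigma(t)=y(t)\sinh t$. By (2.1), $\sigma'=y^2/y(0)$. Since $(y/\kappa_i)'=y^2$ when $\kappa_i\ne0$, we obtain
$$y(t)\kappa_i(t)=(\coth t+a(t))\Big(1-\frac1{1+\sigma(t)\kappa_i(0)}\Big).\tag{2.3}$$
The parallels stay smooth near the geodesic as long as all the numbers $1+\sigma\kappa_i(0)$ are positive.

On a minimal hypersurface $\Gamma\subset\mathbb H$ the function $y$ is harmonic. We write
$$L_\Gamma f=y^{-1}\Delta_\Gamma(yf)=\Delta_\Gamma f+\frac2y\langle\nabla^\Gamma y,\nabla^\Gamma f\rangle,$$
and set
$$\psi(t)=\int_0^te^{-2s}(\sinh s)^{\frac1n-1}\,ds .$$

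**Lemma 2.1.** *Let $\Sigma$ be as in Theorem 1.3, and put $b=d(\cdot,\Sigma)$. Let $Z\in\mathbb H\setminus\Sigma$, and let $N$ be the unit tangent at $Z$ of a shortest geodesic from $\Sigma$ to $Z$. For every $\delta>0$ there is a smooth function $\tilde b\ge b$ near $Z$ such that, at $Z$, we have $\tilde b=b$, $y\nabla\tilde b=N$, and:*

(a) *$\operatorname{div}(y\nabla\tilde b)\le\delta$;*

(b) *$L_\Gamma\psi(\tilde b)\le\delta$ for every minimal hypersurface $\Gamma$ through $Z$.*

*Proof.* Let $Y$ be the initial point of the geodesic and $t=b(Z)$. The hyperbolic ball of radius $t$ about $Z$ is a Euclidean ball of radius $\sigma=y(Z)\sinh t$. It touches $\Sigma$ at $Y$. Hence the principal curvatures at $Y$ satisfy $1+\sigma\kappa_i\ge0$, and $\sum\kappa_i=0$ by minimality.

Take a small hypersurface tangent to $\Sigma$ at $Y$, with shape operator increased by $\varepsilon I$. Near $Y$ it lies on the side of $\Sigma$ opposite to the geodesic. Let $\tilde b$ be the arclength along its normal geodesics. This function is smooth near $Z$. Also $\tilde b\ge b$, since these geodesics meet $\Sigma$.

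By (2.3), the level set of $\tilde b$ through $Z$ has
$$yA=(\coth t+a)(I-B^{-1})\quad\text{on }N^\perp,$$
where $B$ is positive definite and $\operatorname{tr}B=n(1+\sigma\varepsilon)$. Extend $A$ by $AN=0$.

Let $\nu$ be a unit vector and $c=|\langle\nu,N\rangle|$. The trace of $A$ on $\nu^\perp$ equals $\operatorname{tr}(WA)$, where $W$ is a symmetric operator on $N^\perp$ with eigenvalues $1,\dots,1,c^2$. The Cauchy–Schwarz inequality gives
$$\operatorname{tr}(WB^{-1})\operatorname{tr}B\ge(\operatorname{tr}W^{1/2})^2=(n-1+c)^2.$$
Since $n-1+c^2-(n-1+c)^2/n=(1-\frac1n)(1-c)^2$, it follows that
$$y\operatorname{tr}_{\nu^\perp}A\le\Big(1-\frac1n\Big)(\coth t+a)(1-c)^2+O(\varepsilon).\tag{2.4}$$
The field $y\nabla\tilde b$ is the unit normal of the level sets, so its divergence is $\operatorname{tr}A$. Taking $\nu=N$ proves (a).

For (b), the identity $y|\nabla\tilde b|=1$ gives
$$y^2\nabla^2\tilde b=yA-\mathbf e\otimes N-N\otimes\mathbf e+aN\otimes N .$$
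Let $\nu$ be the normal of $\Gamma$, and take the trace on $\nu^\perp$. The mixed terms cancel against the drift in $L_\Gamma$. Using (2.4) and $(1-c)^2\le1-c^2$, we get
$$y^2L_\Gamma\tilde b=y\operatorname{tr}_{\nu^\perp}A+a(1-c^2)\le\Big[\Big(1-\frac1n\Big)\coth t+2\Big](1-c^2)+O(\varepsilon).$$
The bracket equals $-\psi''(t)/\psi'(t)$, and $y^2|\nabla^\Gamma\tilde b|^2=1-c^2$. The chain rule yields (b) for small $\varepsilon$. ∎

By (a), $b$ is a supersolution in the barrier sense, and hence in the sense of distributions. Thus
$$\mathfrak m=-\operatorname{div}(y\nabla b)\ \text{ is a nonnegative measure on }\mathbb H\setminus\Sigma.\tag{2.5}$$
Note that $y^{-1}\operatorname{div}(y\nabla\,\cdot\,)$ is the Laplacian of $\mathbb R^n\times\mathbb R^2$ acting on axially symmetric functions.

### 2.2. The case of equality

**Lemma 2.2.** *Let $f$ be locally Lipschitz on a connected open set $U\subset\mathbb H$. Suppose that $\operatorname{div}(y\nabla f)=0$ weakly and $y|\nabla f|=1$ almost everywhere. Then, up to an additive constant, $f$ equals $\pm\ln y$ or*
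$$\operatorname{arsinh}\frac{\langle x,v\rangle-c}{y},\qquad |v|=1,\quad c\in\mathbb R .$$

*Proof.* The function $f$ is real analytic. Its level sets are minimal and hyperbolically parallel. Summing (2.2) over $i$ gives $\sum\kappa_i^2=0$, so they are flat. Locally, $f$ is therefore a constant plus the signed hyperbolic distance to a Euclidean hyperplane. These are the functions listed, and analyticity extends the identity to $U$. ∎

## 3. The angular density estimates

### 3.1. A Jensen inequality

For $R>1$ put
$$\eta_R(X)=\big(\max(|X|,1)^{-n}-R^{-n}\big)_+ .$$
Then $\int_\Pi\eta_R=\omega_{n-1}\ln R$. Let $\bar b(r)$ be the mean of $b$ over the hemisphere $\partial B_r\cap\mathbb H$ with respect to the weight $y$. It is finite, because $b$ grows at most like $\ln(1/y)$ there.

**Lemma 3.1.** *Let $\Sigma$ be as in Theorem 1.3, and suppose that $\overline\Sigma\cap\Pi$ has measure zero in $\Pi$. Then*
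$$2\int_\Sigma\eta_R\ \ge\ \omega_{n-1}\big(\ln R+\bar b(R)-\bar b(1)\big)+\int\eta_R\,d\mathfrak m.\tag{3.1}$$

*Proof.* First let $\eta\ge0$ be Lipschitz with compact support in $\mathbb H$. Test (2.5) with $\eta\min(b/\delta,1)$. Since $y|\nabla b|^2=1/y$ almost everywhere,
$$\int\eta\min(b/\delta,1)\,d\mathfrak m=\int\min(b/\delta,1)\,y\langle\nabla b,\nabla\eta\rangle+\frac1\delta\int_{\{b<\delta\}}\frac\eta y .$$
On the support of $\eta$, the set $\{b<\delta\}$ is covered by normal geodesics issuing to both sides of a compact part of $\Sigma$. The volume element along them is $(1+O(\delta))\,y\,dt\,d\mathcal H^n$. So the last term is at most $2\int_\Sigma\eta+O(\delta)$. Letting $\delta\to0$, we obtain
$$\int\eta\,d\mathfrak m\le\int_{\mathbb H}y\langle\nabla b,\nabla\eta\rangle+2\int_\Sigma\eta .\tag{3.2}$$

Apply (3.2) to $\eta_R\chi_\varepsilon(y)$, where $\chi_\varepsilon$ increases linearly from $0$ to $1$ on $[\varepsilon,2\varepsilon]$. Differentiating $\chi_\varepsilon$ produces the term
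$$\frac1\varepsilon\int_{\{\varepsilon<y<2\varepsilon\}}\eta_R\,y\,\partial_yb .$$
Fix $x\in\Pi\setminus\overline\Sigma$. For small $y$, a shortest geodesic from $\Sigma$ to $(x,y)$ starts at a definite Euclidean distance from $x$. It is therefore a descending vertical segment, or an arc of a circle of radius bounded below that ends while descending. Thus $y\,\partial_yb\to-1$ as $y\to0$, through points of differentiability. By dominated convergence, the displayed term tends to $-\int_\Pi\eta_R$. Hence
$$\int\eta_R\,d\mathfrak m+\omega_{n-1}\ln R\le\int_{\mathbb H}y\langle\nabla b,\nabla\eta_R\rangle+2\int_\Sigma\eta_R .$$

Finally use polar coordinates $X=r\xi$, with $\xi$ in the unit hemisphere $S^n_+$. Since $n\int_{S^n_+}\xi_{n+1}=\omega_{n-1}$,
$$\int_{\mathbb H}y\langle\nabla b,\nabla\eta_R\rangle=-n\int_1^R\!\!\int_{S^n_+}\xi_{n+1}\,\partial_r\big(b(r\xi)\big)\,d\xi\,dr=-\omega_{n-1}\big(\bar b(R)-\bar b(1)\big).$$
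This proves (3.1). ∎

### 3.2. Proof of Theorem 1.3

Choose $\tau>0$ such that $\Sigma\cap\{y>\tau\}$ is nonempty and $\Sigma\cap\{y=\tau\}$ has zero area. Replace $\Sigma$ by its part above height $\tau$, translated down by $\tau$. This increases neither $\Theta$ nor $\mu$. The new hypersurface has finite area in bounded sets and satisfies the hypothesis of Lemma 3.1.

Let $p\le1$ be such that $y\le C(1+|X|)^p$ on $\Sigma$. For $X\in\Sigma$ and a point $Z$ of height $z$, we have
$$e^{d(X,Z)}\ge\max\Big(\frac zy,\ \frac{|X-Z|^2}{yz}\Big).$$
Let $|Z|=R\ge1$. Use the first entry when $|X|\le2R$ and the second when $|X|>2R$. This gives
$$b(Z)\ge(1-p)\ln R+\ln(z/R)-C.$$
Consequently $\bar b(R)\ge(1-p)\ln R-C$.

Divide (3.1) by $\ln R$ and use $\eta_R\le\min(1,|X|^{-n})$ on $B_R$. We find $2\Theta(\Sigma)\ge(2-p)\omega_{n-1}$. Let $p\downarrow\mu$, or take $p=1$ if $\mu=1$. ∎

### 3.3. Proof of Theorem 1.1

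Choose coordinates with $H=\Pi$. Integration by parts in the radial variable gives $\Theta(\Sigma)=\omega_{n-1}\theta$. Every component of $\Sigma\setminus H$ is properly immersed in one of the two open half-spaces. By Theorem 1.3, each has angular density at least $\omega_{n-1}/2$.

The lower limit of a sum is at least the sum of the lower limits. So any $k$ components satisfy $k\,\omega_{n-1}/2\le\omega_{n-1}\theta$. ∎

### 3.4. Proof of Corollary 1.4

Let $\Sigma\subset\mathbb H$ be the cone over the interior of $M$. Then $b$ is invariant under dilations, so $\bar b$ is constant. Also $\int_\Sigma\eta_R=|M|\ln R$. Thus (3.1) gives $2|M|\ge\omega_{n-1}$, and equality forces $\mathfrak m=0$.

In that case, let $U$ be a component of $\mathbb H\setminus\Sigma$. By Lemma 2.2, $b$ agrees on $U$ with one of the functions $f$ listed there. By dilation invariance, $f$ is of the second type with $c=0$. Since $b$ vanishes on $\partial U\cap\mathbb H$, the set $U$ is open and closed in the connected set $\{f>0\}$. Hence $U=\{f>0\}$, and $\Sigma$ contains the half-hyperplane $\{f=0\}$. This already accounts for all the area of $M$. ∎

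## 4. Proof of Theorem 1.2

Let $\Sigma_j$ be the graph of $w_j$ over $G_j$, and put
$$E_j=\{(x,y):0<y\le w_j(x)\}.$$
The sets $E_j$ are disjoint and closed in $\mathbb H$. Their boundaries in $\mathbb H$ are the $\Sigma_j$, and $d(E_1,E_2)=D$.

### 4.1. The distance is nearly attained at every large scale

**Lemma 4.1.** *Let $\Lambda>8\sinh D$ and $D'>D$. For every sufficiently large $\rho$ there is $X=(x,\rho)\in E_1$ with $|x|\le2\Lambda\rho$ and $d(X,E_2)<D'$.*

*Proof.* Define $\alpha_*\in(0,\pi/2]$ by $\tan(\alpha_*/2)=e^{-D}$, so that $\cot\alpha_*=\sinh D$. Choose $\alpha'\in(0,\alpha_*)$ with $\cot\alpha'\le\Lambda/8$. For $K\ge1$ put
$$\ell=K\Big(y-\frac{|x|^2}{\Lambda^2}\Big),\qquad q=e^\ell-\frac12,\qquad \mathcal R=\{0<y\le1,\ q\ge0\}.$$
On $\mathcal R$ we have $|x|\le2\Lambda$.

Suppose that a minimal hypersurface $\Gamma$ passes through a point of $\mathcal R$ with inclination $\alpha\in[\alpha',\pi/2]$ to the horizontal. At that point,
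$$\langle\nabla^\Gamma y,\nabla^\Gamma\ell\rangle\ge K\sin^2\alpha\,\Big(1-\frac4\Lambda\cot\alpha\Big)\ge\frac K2\sin^2\alpha .$$
Hence $|\nabla^\Gamma\ell|\ge\frac K2\sin\alpha'$, while $\Delta_\Gamma\ell\ge-2nK/\Lambda^2$. Fix $K$ so large that
$$L_\Gamma q>0\quad\text{at every such point.}\tag{4.1}$$

Write $b=d(\cdot,E_2)$. Let $\varepsilon>0$ be small, depending only on the constants already chosen and on $D'$. Pick $X_0\in E_1$ with $\psi(b(X_0))<\psi(D)+\varepsilon$.

Dilate everything by $1/\rho$; this is a hyperbolic isometry. For all large $\rho$ we then have $X_0\in\mathcal R$ and $q(X_0)>1/4$. Choose $\varepsilon'>0$ so small that
$$\Psi=\psi(b)-\psi(D)-4\varepsilon q+\frac{\varepsilon'}y$$
is negative at $X_0$. Since $b\ge D$ on $E_1$, the function $\Psi$ attains a negative minimum over $E_1\cap\mathcal R$ at some point $X$. There $q>0$ and
$$\psi(b)-\psi(D)+\frac{\varepsilon'}y\le4e^K\varepsilon.\tag{4.2}$$
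In particular $b(X)<D'$ for small $\varepsilon$. It remains to show that $y(X)=1$.

Suppose that $y(X)<1$. Replace $b$ by the upper support $\tilde b$ from Lemma 2.1 for $\Sigma_2$. The resulting smooth function $\tilde\Psi$ has a local minimum over $E_1$ at $X$. By (4.2),
$$y\nabla\tilde\Psi=\psi'(b)N+O(\varepsilon),\qquad \psi'(b)\ge\psi'(D')>0 .$$
So $X$ is not an interior point of $E_1$. Thus $X\in\Sigma_1$, and the upward normal of $\Sigma_1$ at $X$ is $-N+O(\varepsilon)$.

The shortest geodesic from $E_2$ to $X$ leaves $\Sigma_2$ along its upward normal, so $\gamma(0)<\pi/2$. By (2.1), the angle $\beta$ between $-N$ and $\mathbf e$ satisfies $\tan(\beta/2)\ge e^{-b(X)}$. By (4.2), $b(X)\to D$ as $\varepsilon\to0$. For small $\varepsilon$, the inclination of $\Sigma_1$ at $X$ therefore exceeds $\alpha'$.

Now $L_{\Sigma_1}(1/y)=0$. Hence Lemma 2.1(b) and (4.1) give $L_{\Sigma_1}\tilde\Psi<0$ at $X$ for small $\delta$. This is impossible at a local minimum. ∎

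### 4.2. Limits of subgraphs

Call a set *inward minimizing* if removing a relatively compact part of it never decreases its perimeter. Each $E_j$ is inward minimizing in $\mathbb H$. Indeed, the field $(-\nabla w_j,1)/\sqrt{1+|\nabla w_j|^2}$ is a calibration on $G_j\times\mathbb R$, which contains $E_j$.

Let $A$ be inward minimizing and equal to the closure of its interior, with smooth boundary. Removing balls and applying the isoperimetric inequality gives, for balls in the domain,
$$\mathcal H^n(\partial A\cap B_r(X))\le Cr^n,\qquad |A\cap B_r(X)|\ge cr^{n+1}\ \text{ if }X\in A.\tag{4.3}$$

We represent perimeter minimizers by open sets. We use their standard compactness, density and regularity theory, and that of stationary integral varifolds [8, 13]. We also need three results in $\mathbb R^{n+1}$.

1. If the supports of two stationary integral $n$-varifolds intersect in an $\mathcal H^{n-2}$-null set, then they are disjoint (Ilmanen [6]).
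2. If the support of a stationary $n$-varifold lies on one side of a connected smooth minimal hypersurface and touches it, then it contains that hypersurface (Solomon and White [14]).
3. If $F\ne\emptyset,\mathbb R^{n+1}$ is locally perimeter minimizing in all of $\mathbb R^{n+1}$, then $F$ and the regular part of $\partial F$ are connected (Bombieri and Giusti [3]).

The singular set of such a $\partial F$ has dimension at most $n-7$. So these results imply:

$(*)$ *A stationary integral $n$-varifold supported in $\overline F$, whose support meets $\partial F$, has multiplicity at least one on all of $\partial F$.*

**Lemma 4.2.** *Let $A_k$ be inward minimizing sets as above, with smooth minimal boundaries, in balls exhausting $\mathbb R^{n+1}$. Suppose that $A_k\to A$ locally in the Hausdorff sense. Suppose also that $A\subset\overline F$ and $A\cap\partial F\ne\emptyset$, where $F$ is locally perimeter minimizing in $\mathbb R^{n+1}$. Then $A_k\to F$ in $L^1_{\rm loc}$.*

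*Proof.* It suffices to prove this along a subsequence of any given subsequence. By (4.3), we may assume that $\partial A_k$ converges to a stationary integral varifold $V$ with $\|V\|(B_r)\le Cr^n$. Its support is the Hausdorff limit of $\partial A_k$. It lies in $\overline F$ and contains $A\cap\partial F$. By $(*)$,
$$V=|\partial F|+V',$$
where $|\partial F|$ is the multiplicity-one varifold of $\partial F$, and $V'$ is stationary, integral and supported in $\overline F$.

We first show that $V$ cannot have multiplicity at least two on all of $\partial F$. Fix $\delta<1/(2n)$. At a regular point of $\partial F$, take a cylinder $Q$ of small radius $r$ and height $2\delta r$, centered there and with axis normal to $\partial F$. For small $r$, the hypersurface $\partial F$ crosses $Q$ as a graph, and one closed face of $Q$ lies outside $\overline F$. For large $k$, the set $A_k$ misses that face.

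Comparing $A_k$ with $A_k\setminus Q$, we see that $\mathcal H^n(\partial A_k\cap Q)$ is at most the area of the other face plus the lateral area. Hence
$$\|V\|(Q)\le(1+2n\delta)\,\mathcal H^n(\partial F\cap Q)<2\,\mathcal H^n(\partial F\cap Q).$$

Now suppose that $V'\ne0$. Blow down $F$ and $V'$ along a common sequence, obtaining $F_\infty$ and $V'_\infty$. The varifold $V'_\infty$ is supported in $\overline{F_\infty}$. By monotonicity, its support contains the origin, which also lies in $\partial F_\infty$. By $(*)$, the blow-down
$$V_\infty=|\partial F_\infty|+V'_\infty$$
has multiplicity at least two on $\partial F_\infty$. But a diagonal sequence of dilates of the $A_k$ satisfies the hypotheses of the lemma with $F_\infty$, and its boundaries converge to $V_\infty$. This contradicts the preceding step.

Therefore $V'=0$, and $\partial A_k\to\partial F$. Since $F$ is connected, a subsequence of $A_k$ converges in $L^1_{\rm loc}$ either to $F$ or to the empty set. The second possibility contradicts (4.3). ∎

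### 4.3. The case $D=0$

Here $\Lambda$ in Lemma 4.1 may be arbitrarily small. So the Euclidean distance from $\rho\mathbf e$ to each $E_j$ is $o(\rho)$. Choose $t_k\to\infty$ so slowly that the distances from the origin to
$$A_k^j=E_j/\rho_k-t_k\mathbf e,\qquad j=1,2,$$
tend to zero. Pass to Hausdorff limits $A^j$, both of which contain the origin.

Let $F_k$ minimize perimeter among sets that agree with $A_k^1$ outside $B_{t_k/2}$. Measure all perimeters in a slightly larger ball. We have the standard inequalities
$$P(F\cup A)+P(F\cap A)\le P(F)+P(A),\qquad P(F\setminus A)+P(A\setminus F)\le P(F)+P(A).$$
Together with the inward minimizing property, they show that replacing $F_k$ by $(F_k\cup A_k^1)\setminus A_k^2$ does not increase its perimeter. So we may assume that $F_k$ contains $A_k^1$ and misses $A_k^2$, up to null sets.

A subsequence of $F_k$ converges to a local perimeter minimizer $F$ in $\mathbb R^{n+1}$. By (4.3), $A^1\subset\overline F$ and $A^2\cap F=\emptyset$. In particular $0\in\partial F$. Lemma 4.2, applied to both sides of $\partial F$, gives
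$$A_k^1\to F,\qquad A_k^2\to\mathbb R^{n+1}\setminus F\qquad\text{in }L^1_{\rm loc}.$$

Both limits are subgraphs, and they are complementary. Hence $F=\Omega_1\times\mathbb R$, where $\Omega_1$ is locally perimeter minimizing in $\mathbb R^n$ and $0\in\partial\Omega_1$. Since $t_k\to\infty$, we have $w_j(\rho_kx)/\rho_k\to\infty$ locally in measure on $\Omega_j$.

This is (ii) with $\alpha_1=\alpha_2=\pi/2$. Statement (i) follows because $G_1$ and $G_2$ are disjoint. For $n\le7$, every nontrivial local perimeter minimizer in $\mathbb R^n$ is a half-space, which gives (iii).

### 4.4. The case $D>0$

Fix $\Lambda>8\sinh D$. By Lemma 4.1, the sets $E_j/\rho_k$ meet a fixed compact subset of $\mathbb H$. Along a subsequence they converge locally in the Hausdorff sense to closed sets $E_j^\infty$. These sets are closed under moving points downward in $\mathbb H$.

The convergence also holds in $L^1_{\rm loc}$. Indeed, by (4.3) and monotonicity, a subsequential limit of the boundaries has measure zero. Away from that limit, the characteristic functions converge locally uniformly.

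Put $b_j=d(\cdot,E_j^\infty)$. Then $b_1+b_2\ge D$. By (2.5) and locally uniform convergence,
$$\operatorname{div}(y\nabla b_j)\le0\quad\text{on }\{b_j>0\}.$$
Lemma 4.1, applied at the scales $t\rho_k$, shows that
$$\text{for every }t>0\text{ there is }(x,t)\in E_1^\infty\text{ with }|x|\le2\Lambda t\text{ and }b_2(x,t)=D.\tag{4.4}$$

Take the midpoint of a shortest geodesic from one such point to $E_2^\infty$. Let $U$ be the component of $\{b_1>0,\ b_2>0\}$ containing it. The supersolution $b_1+b_2$ attains its minimum $D$ at the midpoint. By the strong maximum principle, $b_1+b_2\equiv D$ on $U$. Hence $b_1$ solves $\operatorname{div}(y\nabla b_1)=0$ on $U$, and agrees there with one of the functions $f$ of Lemma 2.2.

On $\partial U\cap\mathbb H$ we have $f\in\{0,D\}$. Since $\{0<f<D\}$ is connected, it follows that
$$U=\{0<f<D\},\qquad H_1:=\{f=0\}\subset E_1^\infty,\qquad H_2:=\{f=D\}\subset E_2^\infty .$$
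No point of $H_1\cup H_2$ lies vertically above a point of $U$, because the sets $E_j^\infty$ are closed downward. This excludes $f=\pm\ln y+\text{const}$.

Thus $H_1$ and $H_2$ are half-hyperplanes with a common edge in $\Pi$, and $U$ is the wedge between them. Let $W_j$ be the closed wedge of $\mathbb H\setminus U$ bounded by $H_j$. Let $\Omega_j\subset\Pi$ be its open base, and $\alpha_j$ its opening angle. The same observation gives $\alpha_j\le\pi/2$. The explicit form of $f$ gives
$$D=\operatorname{arsinh}\cot\alpha_1+\operatorname{arsinh}\cot\alpha_2,$$
which is (1.1).

We claim that $E_j^\infty=W_j$ for both $j$. If $\alpha_j<\pi/2$, then $W_j\subset E_j^\infty$ by downward closure. The sets $E_j^\infty$ are disjoint and miss $U$, so the claim follows when both angles are acute.

By (1.1), at most one angle equals $\pi/2$; suppose that it is $\alpha_i$. The other wedge is contained in the other limit, so
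$$H_i\subset E_i^\infty\subset W_i.$$
Choose a point $x_0$ of the edge, and translate $E_i/\rho_k$ by $-(x_0,t_k)$. If $t_k\to\infty$ slowly enough, the translates converge to a set that contains the origin and lies in the closure of the half-space $(\Omega_i-x_0)\times\mathbb R$.

By Lemma 4.2, they converge to this half-space in $L^1_{\rm loc}$. Hence $w_i(\rho_kx)/\rho_k\to\infty$ locally in measure on $\Omega_i$, and $E_i^\infty=W_i$. The claim follows.

The points in (4.4) therefore lie on $H_1$. Letting $t\to0$ shows that the edge contains the origin. The $L^1_{\rm loc}$ convergence $E_j/\rho_k\to W_j$ gives (ii), and (i) again follows from disjointness. This completes the proof of Theorem 1.2. ∎
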